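# The approximation threshold for metric k-means, and the optimal fairness factor for individually fair clustering

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time $(1+8/e+\varepsilon)$-approximation for metric $k$-means with candidate facilities, matching the known NP-hardness bound. The algorithm also respects individual fairness radii up to a factor $4.5$. With fairness factor $3$, we approximate the sum of $p$-th powers of distances within $(3^p+1)/2+\varepsilon$, improving on $16^p$. Finally, fairness below $3$ with any constant cost ratio would give a constant-factor approximation for Densest $K$-Subgraph on graphs containing a $K$-clique.

## 1. Problem and results

An instance consists of clients $J$ and facilities $F$ in a finite rational metric, an integer $k$, and radii $r(j)\in[0,\infty]$. Fix an integer $p\ge1$ and let $\mathrm{cost}(S)=\sum_j d(j,S)^p$. A set $S\subseteq F$ is *$\gamma$-fair* if $d(j,S)\le\gamma r(j)$ for every $j$.

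Let OPT be the least cost of a 1-fair set of at most $k$ facilities; we assume that one exists. An *$(a,\gamma)$-approximation* returns a $\gamma$-fair set of at most $k$ facilities with cost at most $a\cdot\mathrm{OPT}$.

Infinite radii give ordinary $k$-median ($p=1$) and $k$-means ($p=2$). *Individually fair clustering* [JKL, MV] is the case where $F=J$ has $n$ points and $r(j)$ is the least radius of a ball around $j$ containing at least $n/k$ points.

**Previous results.** If cost is ignored, a 2-fair solution to individually fair clustering can always be found [JKL]. The known guarantees that include cost are:

- $(p^{O(p)},7)$, by Mahabadi and Vakilian [MV];
- $(2^{p+2},8)$, by Chakrabarty and Negahbani [CN];
- $(16^p+\varepsilon,3)$, and $(7.081+\varepsilon,3)$ for $p=1$, by Vakilian and Yalçıner [VY].

Without fairness, a recent preprint [OAI] reaches the threshold $1+2/e$ for $k$-median. For metric $k$-means the ratio has fallen from $9+\varepsilon$ [ANSW] to $5+\varepsilon$ [B1] and $4.9+\varepsilon$ [A+]. Every ratio below $1+8/e\approx3.943$ is NP-hard [F, JMS].

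**Theorem 1.** For $p=2$ and every fixed $\varepsilon>0$, there is a deterministic polynomial-time $(1+8/e+\varepsilon,\ 4.5)$-approximation. In particular, if $\mathrm P\ne\mathrm{NP}$, the approximation threshold of metric $k$-means with candidate facilities is exactly $1+8/e$.

**Theorem 2.** For every fixed $p$ and $\varepsilon>0$, there is a deterministic polynomial-time $\big(\frac{3^p+1}{2}+\varepsilon,\ 3\big)$-approximation.

At fairness $3$, this lowers the ratio from $7.081+\varepsilon$ to $2+\varepsilon$ for $k$-median, and from $256+\varepsilon$ to $5+\varepsilon$ for $k$-means.

**Theorem 3.** Suppose individually fair clustering has a polynomial-time $(a,\gamma)$-approximation for some constants $p$, $a$ and $\gamma<3$. Then, in any graph containing a $K$-clique, one can find in polynomial time $K$ vertices spanning $\Omega(K^2)$ edges.

By Manurangsi's reduction [M], this conclusion would let one decide 3SAT with $n$ clauses in time $2^{n^{3/4+o(1)}}$. Barring that, the fairness factor $3$ is optimal.

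We do not determine whether cost $1+8/e+\varepsilon$ and fairness $3$ are simultaneously attainable. We also do not claim that $1+8/e$ is optimal when $F=J$.

**Methods and credit.** The open-and-erase process and Lemma 6 are due to Byrka et al. [B1]. Tapered erasure and the time-dependent potential were introduced for $k$-median in [OAI]. Our Lemma 4 follows the formulation of Hajiaghayi, Mahdian and Mirrokni [HMM].

There are three new ingredients:

1. A tight drift inequality for squared distances (Section 3).
2. A way to open at most $k$ facilities while preserving radii (Section 4). The roundings in [B1, B2, OAI] open $k+O(1)$ facilities and then apply the reduction of [LS], which does not preserve radii. We avoid that reduction by combining biased moves as in [B2] with sparsification and iterative rounding as in [KLS].
3. The reduction proving Theorem 3 (Section 5).

## 2. One rounding step

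Let $z\in[0,1]^F$ satisfy $z(F)\ge1$, and consider only facilities in its support. Fix a *taper* $P\in[0,1/2)$. Opening $h$ will erase a fraction $q_{hi}$ of $z_i$.

If $P>0$ and the mass at distance $0$ from $i$ is less than $1$, set
$$q_{hi}=\min\{1,\ (1-d(i,h)/\ell_i)_+/P\},$$
where $\ell_i>0$ is the least value for which $\sum_h z_hq_{hi}=1$. Otherwise, let $(z_hq_{hi})_h$ be a nearest unit of mass to $i$, and let $\ell_i$ be the largest distance it uses. In both cases,
$$\sum_h z_hq_{hi}=1,\qquad \begin{cases}d(i,h)\le(1-Pq_{hi})\ell_i&\text{if }q_{hi}>0,\\ d(i,h)\ge(1-Pq_{hi})\ell_i&\text{if }q_{hi}<1.\end{cases}\tag{1}$$

Write $B(j,R)$ for a closed ball. If $z(B(j,R))\ge1$ and $i\in B(j,R)$, then $\ell_i\le2R/(1-P)$. In that situation,
$$q_{hi}>0\ \Longrightarrow\ d(j,h)\le\Big(1+\frac2{1-P}\Big)R.\tag{2}$$

**The potential.** Fix a client $j$, and put $d_i=d(j,i)$ and $f_i=d_i^p$. The client holds an assignment $0\le u\le z$ of mass $m=\sum_i u_i\le1$ and cost $V=\sum_i u_if_i$. Let $b=d(j,S)^p$, where $S$ is the open set. For parameters $\alpha\ge1$ and $\beta\ge0$, its potential is
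$$\phi=(\alpha+\beta m)V+(1-m)b.$$
We allow $b=\infty$ only when $m=1$, and then the last term is zero.

When $h$ opens, $b$ becomes $b_h=\min(b,f_h)$. The client has two options.

- It can keep $u_i'=u_i(1-q_{hi})$. Put $\Delta_h=\sum_i u_iq_{hi}$ and $U_h=\sum_i u_iq_{hi}f_i$. The potential increases by at most
$$I_h=\Delta_hb_h-\alpha U_h-\beta(mU_h+\Delta_hV-\Delta_hU_h).$$
- If $u_h>0$, it can take $u'=0$, which has potential at most $f_h$.

The better option therefore increases the potential by at most
$$D_h=\frac{u_h}{z_h}(f_h-\phi)+\Big(1-\frac{u_h}{z_h}\Big)I_h.$$

If $m=0$, every $D_h$ is zero. Otherwise, let $\mathbb E$ average over facilities with distribution $u/m$, and put
$$\mu=V/m,\qquad\rho_i=\mathbb E_a q_{ai},\qquad\theta_i=1-\rho_i.$$

**Lemma 4.** There are $s_i\in[0,1]$ such that
$$\sum_h z_hD_h\le V\big[1-\alpha-m(\alpha+2\beta)-\beta m^2\big]+m^2\,\mathbb E_iG_i,\tag{3}$$
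where
$$G_i=\theta_i\big(d_i+(1-Ps_i)\ell_i\big)^p+\alpha\rho_if_i+\beta(f_i+\mu)\Big(\frac{s_i}2+m\rho_i\Big(1-\frac{s_i}2\Big)\Big).$$

*Proof.* From $2q_{hi}q_{ha}\le q_{hi}^2+q_{ha}^2$ we get $\Delta_hU_h\le\frac m2\sum_i u_iq_{hi}^2(f_i+\mu)$. By (1), it follows that $I_h\le\sum_i u_iq_{hi}\,\Xi_i(q_{hi})$, where
$$\Xi_i(s)=\min\{b,(d_i+(1-Ps)\ell_i)^p\}-\alpha f_i-\beta m(f_i+\mu)(1-s/2).$$

Let $s_i$ maximize $\Xi_i$ on $[0,1]$. We have
$$\sum_h(z_h-u_h)q_{hi}=1-m\rho_i=(1-m)+m\theta_i.$$
Bound the minimum in $\Xi_i$ by its first argument on the weight $1-m$, and by its second on the weight $m\theta_i$. This gives
$$\sum_h(z_h-u_h)I_h\le m(1-m)b-\alpha V-2\beta mV+m^2\,\mathbb E_iG_i.$$
Adding $\sum_h u_h(f_h-\phi)=V-m\phi$ proves (3). ∎

A *schedule* consists of efficiently computable functions $\alpha(t)\ge1$, $\beta(t)\ge0$ and $0\le P(t)\le P^*<1/2$ for $t\ge0$, with $\alpha$ and $\beta$ smooth. It is *valid* if, at every time and in every state,
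$$\sum_h z_hD_h\le-(\dot\alpha+\dot\beta m)V.\tag{4}$$

**Theorem 5.** A valid schedule gives, for each fixed $\varepsilon>0$, a deterministic polynomial-time $\big(\alpha(0)+\beta(0)+\varepsilon,\ 1+\frac2{1-P^*}\big)$-approximation.

We prove this in Section 4. Together with the next lemma, it gives Theorem 2.

**Lemma 6** ([B1]). The constant schedule $P=\beta=0$, $\alpha=(3^p+1)/2$ is valid.

*Proof.* If $q_{ai}<1$, then $\ell_i\le d_i+d_a$, so $(d_i+\ell_i)^p\le3^{p-1}(2f_i+f_a)$. The quantity $\alpha f_i$ satisfies the same bound. Hence $\mathbb EG_i\le3^p\mu$, and the right side of (3) is at most $V(\alpha-1)(m-1)\le0$. ∎

## 3. A tight schedule for k-means

Let $p=2$ and $v=e^{-t}\in(0,1]$. Define
$$\beta=8\int_0^1xe^{-vx}dx=\frac{8(1-(1+v)e^{-v})}{v^2},\qquad\alpha=9-8e^{-v}-2\beta v,$$
$$\omega=\frac{(\beta-2.35)_+}{1.65}\in[0,1],\qquad P=0.22+0.2\,\omega.$$

Differentiation gives $d\alpha/dv=2\beta-8e^{-v}\ge0$ and $v\,d\beta/dv=-d\alpha/dv$. As $v$ goes from $0$ to $1$, therefore, $\alpha$ increases from $1$, $\beta$ decreases from $4$, and $\alpha+\beta$ decreases from $5$ to $1+8/e$. In terms of $t$,
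$$\dot\alpha=\alpha-1-\beta v^2,\qquad\dot\beta=\alpha+2\beta+2\beta v-9.\tag{5}$$

**Proposition 7.** With these parameters,
$$\mathbb E_iG_i\le\Big(9+\beta\frac{(m-v)^2}{m}\Big)\mu.$$

Substituting this into (3) and using (5) gives exactly (4). Since $1+2/0.58<4.5$, Theorem 1 then follows from Theorem 5. The rest of this section proves the proposition.

### 3.1 Reduction to a quadratic inequality

Hold the distribution $u/m$, the distances, $q$ and $\ell$ fixed. Each $G_i$ is convex in $s_i$, so we may assume $s_i\in\{0,1\}$.

Each $G_i$ is also affine and nondecreasing in $m$. The function $(m-v)^2/m$ is nonnegative and convex, and its tangent at $m=1$ vanishes at
$$m_0=\frac{2v}{1+v}.$$
It therefore suffices to prove $\mathbb EG_i\le(9+\kappa)\mu$ in two cases:

- $m=m_0$ and $\kappa=0$;
- $m=1$ and $\kappa=\beta(1-v)^2$.

Let $\bar d=\mathbb Ed_i$ and $\sigma^2=\mu-\bar d^2$. The quadratic
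$$Q(d)=5.6d^2+0.8d\bar d+2.6\bar d^2+3.4\sigma^2$$
satisfies $\mathbb EQ(d_i)=9\mu$. We will split $\kappa=\kappa_1+\kappa_0$, independently of $i$, and show that
$$G_i-\kappa_1d_i^2-\kappa_0\mu\le Q(d_i)\quad\text{for every }i.\tag{6}$$
Averaging (6) completes the proof.

Fix $i$ and drop its index. Put
$$c=1-Ps,\qquad Z=d+c\ell,\qquad X=(1+c)d+c\bar d.$$
The left side of (6) equals $\theta Z^2+Ad^2+C\mu$, where $A$ and $C$ are affine in $\rho$:
$$A=\alpha\rho+\beta\big(\tfrac s2+m\rho(1-\tfrac s2)\big)-\kappa_1,\qquad C=\beta\big(\tfrac s2+m\rho(1-\tfrac s2)\big)-\kappa_0.$$

Let $W=\mathrm{Var}_a(q_{ai})\in[0,\rho\theta]$. By (1) and the triangle inequality,
$$(1-q_{ai})(1-Pq_{ai})\ell\le(1-q_{ai})(d+d_a).$$
Average over $a$, and apply Cauchy–Schwarz to the covariance of $q_{ai}$ and $d_a$:
$$\theta\ell\le\theta(d+\bar d)+\sigma\sqrt W+P\ell(\rho\theta-W).$$

Substitute this into $\theta Z^2=2Z(\theta d+c\theta\ell)-\theta Z^2$. We see that (6) follows from
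$$\theta(2ZX-Z^2)+2cZ\sigma\sqrt W+2PZ(Z-d)(\rho\theta-W)+Ad^2+C(\bar d^2+\sigma^2)\le Q(d).\tag{7}$$

For a given $s$, call $(P,A,C)$ *good* if (7) holds for all $\rho\in[0,1]$, $Z\ge d\ge0$, $\bar d,\sigma\ge0$ and $W\in[0,\rho\theta]$.

Inequality (7) is affine in $(P,A,C)$, so the good triples form a convex set. Decreasing $A$ or $C$ preserves goodness. When $s=0$, so does decreasing $P$.

### 3.2 Six good triples

Write $\langle x,y\rangle$ for the affine function $x\theta+y\rho$.

**Lemma 8.** The following triples are good.

| | $s$ | $P$ | $A$ | $C$ |
|---|---|---|---|---|
| $T_1$ | 0 | .22 | ⟨0, 4⟩ | ⟨0, 2.35⟩ |
| $T_2$ | 0 | .42 | ⟨0, 2.35⟩ | ⟨0, 1.5⟩ |
| $T_3$ | 0 | .38 | ⟨0, 4⟩ | ⟨−1.3, 2.35⟩ |
| $T_4$ | 0 | .42 | ⟨−1.35, 3.65⟩ | ⟨−1.3, 2.35⟩ |
| $T_5$ | 1 | .22 | ⟨1.18, 4⟩ | ⟨1.18, 2.43⟩ |
| $T_6$ | 1 | .42 | ⟨2, 4⟩ | ⟨2, 2.43⟩ |

*Proof.* Put $N=3.4-C$. In every row, $N>c^2\rho$. Apply
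$$2cZ\sigma\sqrt W\le N\sigma^2+c^2Z^2W/N.$$
The terms in $\sigma$ now cancel in (7). What remains is affine in $W$, so only $W=\rho\theta$ and $W=0$ matter. Maximizing over $Z$, it suffices to show
$$\frac{\theta X^2}{1-c^2\rho/N}\le Y\qquad\text{and}\qquad\frac{\theta(X-P\rho d)^2}{1-2P\rho}\le Y,\tag{8}$$
where $Y=(5.6-A)d^2+0.8d\bar d+(2.6-C)\bar d^2$.

For $s=0$, the first inequality does not involve $P$ and is monotone in $A$ and $C$. Checking it for $T_1$ therefore covers $T_2,T_3,T_4$.

The form $Y$ is positive definite, with determinant $\Theta=(5.6-A)(2.6-C)-0.16\ge0.112$. Cauchy–Schwarz gives $(xd+y\bar d)^2\le Y\,\mathcal R(x,y)/\Theta$, where
$$\mathcal R(x,y)=(2.6-C)x^2-0.8xy+(5.6-A)y^2.$$
The two inequalities in (8) thus follow from nonnegativity of the polynomials
$$g_1(\rho)=\Theta(N-c^2\rho)-\theta N\,\mathcal R(1+c,c),$$
$$g_2(\rho)=\Theta(1-2P\rho)-\theta\,\mathcal R(1+c-P\rho,c).$$

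Both are positive at $\rho=1$. Write each as $g(\rho)=g(1)\rho^4+\theta\,\tilde g(\rho)$. Expansion gives the following coefficients of the cubic $\tilde g$, rounded down.

| | $1$ | $\rho$ | $\rho^2$ | $\rho^3$ |
|---|---|---|---|---|
| $T_1,g_1$ | 0 | .016 | .012 | .012 |
| $T_1,g_2$ | 0 | .016 | 2.076 | .248 |
| $T_2,g_2$ | 0 | .176 | .528 | .811 |
| $T_3,g_2$ (*) | 2.08 | −6.613 | 5.042 | .584 |
| $T_4,g_2$ (*) | 5.995 | −14.741 | 8.562 | .696 |
| $T_5,g_1$ | .086 | 1.254 | −.504 | .040 |
| $T_5,g_2$ | .038 | .546 | .565 | .123 |
| $T_6,g_1$ | .033 | .714 | −.021 | .070 |
| $T_6,g_2$ (*) | .024 | −.081 | .063 | .093 |

The unstarred rows are nonnegative on $[0,1]$, using at most $\rho^2\le\rho$. In the starred rows, use $\rho^3\ge1.4\rho^2-0.49\rho$. The resulting lower bounds are
$$2.08-6.9\rho+5.85\rho^2,\qquad5.995-15.083\rho+9.536\rho^2,\qquad0.024-0.127\rho+0.193\rho^2.$$
Each has negative discriminant. ∎

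### 3.3 The actual triples are good

Put $y=\beta m_0$.

**Lemma 9.** For $0<v\le1$:

- (a) $\alpha+\beta(1+2v-v^2)\le6.35$, and hence $\alpha+\beta+y\le6.35$.
- (b) $\beta(2v-v^2)\le2.35$, $\ \beta+y\le4.86$, and $\beta+2y\le7$.
- (c) If $v\ge3/4$, then $\alpha+\beta\le4$. If $v\le3/4$, then $\alpha\le1.53$ and $\beta>2.35$.
- (d) If $\omega>0.8$, then $\beta(2v-v^2)\le1$.

*Proof.* (a) The left side equals $1+8\psi(v)$, where $\psi=ve^{-v}+\beta/8$. The function $\psi$ is concave, because $\psi''\le-1/e+1/4$. Direct evaluation gives $\psi(0.61)<0.668$ and $|\psi'(0.61)|<0.001$. Hence $\psi<0.6687$ on $(0,1]$. For the consequence, use $m_0\le2v-v^2$.

(b) The alternating series for $\beta$ gives
$$\beta\le4-\tfrac83v+v^2-\tfrac15v^3\le\frac4{1+\frac23v+0.19v^2}.\tag{9}$$
The second inequality follows by multiplying out. Using the last bound, the three claims reduce to nonnegativity of
$$2.35-6.44v+4.44v^2,\qquad0.86-3.9v+4.16v^2+0.92v^3,\qquad3-8.34v+5.99v^2.$$
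In the middle expression use $v^3\ge0.8v^2-0.16v$. All three resulting quadratics have negative discriminant.

(c) At $v=3/4$ we have $\alpha=1.5227\ldots$ and $\beta=2.4655\ldots$. The claims follow by monotonicity.

(d) Here $\beta>3.67$. By (9) and monotonicity, $v<2/15$, so $4(2v-v^2)<1$. ∎

We now choose $\kappa_0,\kappa_1$ and compare with Lemma 8.

**Case $m=m_0$.** Take $\kappa_0=\kappa_1=0$.

For $s=0$, we have $A=\langle0,\alpha+y\rangle$ and $C=\langle0,y\rangle$. We claim that
$$\alpha+y\le4-1.65\omega,\qquad y\le2.35-0.85\omega.$$
If $\omega=0$, this follows from (c) and $y\le\beta$. Otherwise $\beta=2.35+1.65\omega$, and it follows from (a) and (b). So our triple has the same $P$ as $(1-\omega)T_1+\omega T_2$, and no larger $A$ or $C$.

For $s=1$, we have $A=\langle\frac\beta2,\alpha+\frac{\beta+y}2\rangle$ and $C=\langle\frac\beta2,\frac{\beta+y}2\rangle$. Here $\beta/2\le1.18(1-\omega)+2\omega$, and $(\beta+y)/2\le2.43$ by (b). Moreover, by (a) and (c),
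$$\alpha+\tfrac{\beta+y}2\le\min\big\{\alpha+\beta,\ \tfrac{\alpha+6.35}2\big\}\le4.$$
So the triple is dominated by $(1-\omega)T_5+\omega T_6$.

**Case $m=1$.** Take $\kappa_0=1.65\omega$ and $\kappa_1=\beta(1-v)^2-\kappa_0$. If $\omega>0$, then $\kappa_1=2.35-\beta(2v-v^2)$. Parts (a)–(c) give
$$\kappa_1\ge0,\qquad\alpha+\beta-\kappa_1\le4,\qquad\beta-\kappa_0\le2.35.$$

For $s=1$, the triple is again dominated by $(1-\omega)T_5+\omega T_6$.

For $s=0$, we have $A\le\langle0,4\rangle$ and $C\le\langle-1.65\omega,2.35\rangle$. If $\omega\le0.8$, the triple is dominated by $(1-\omega/0.8)T_1+(\omega/0.8)T_3$. If $\omega>0.8$, then $\kappa_1\ge1.35$ by (d). Since $\alpha+\beta\le5$ and $P\le0.42$, the triple is dominated by $T_4$.

This proves (6), and with it Proposition 7. ∎

## 4. Opening at most k facilities: proof of Theorem 5

Fix a rational $\varepsilon\le1/4$ and put $\gamma=1+2/(1-P^*)\ge3$. It suffices to prove the ratio $\alpha(0)+\beta(0)+O(\varepsilon)$.

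By trying polynomially many scalings, we may assume $2^{-p}<\mathrm{OPT}\le1$. If $\mathrm{OPT}=0$, we instead scale so that all positive distances are at least $1$. Either way, for small $\varepsilon$, an additive error $O(\varepsilon)$ is acceptable.

Replace $\alpha(t)$ by $\alpha(t)+\varepsilon e^t$. The schedule stays valid, because the coefficient of $\alpha$ in $\sum_h z_hD_h$ is
$$-mV-V+\sum_h u_hU_h\le-V.$$
Choose an integer horizon $H$ with $\varepsilon e^H\ge18^p$. We will later choose a large constant $L$, and then a small constant $\tau$.

### 4.1 Guessing and the linear program

Let $O$ be an optimal solution and put $o_j=d(j,O)$. Start with $J'=J$ and $S_0=\emptyset$. While some $j\in J'$ satisfies
$$|J'\cap B(j,\varepsilon o_j)|\,o_j^p>\tau,$$
add its optimal center to $S_0$ and remove that ball from $J'$.

Each round removes optimal cost at least $(1-\varepsilon)^p\tau$. Each removed client $j'$ satisfies $d(j',S_0)\le\frac{1+\varepsilon}{1-\varepsilon}o_{j'}$.

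Next, add to $S_0$ every optimal center whose cluster in $J'$ costs more than $\tau$. The pair $(S_0,J')$ is determined by $O(2^p/\tau)$ points. We enumerate all possibilities and return the cheapest feasible output, so we may assume the pair is known.

For $j\in J'$, let $R_j$ be the largest $R\in\{d(j,i):i\in F\}$ with $|J'\cap B(j,\varepsilon R)|R^p\le\tau$. Then $o_j\le R_j$.

Consider a nonempty cluster $\mathcal C\subseteq J'$ of a center in $O\setminus S_0$, and put $x=(2\tau/|\mathcal C|)^{1/p}$. At least half of $\mathcal C$ lies within distance $x$ of that center. For $j\in\mathcal C$, either $\varepsilon R_j<o_j+x$, or $B(j,\varepsilon R_j)$ contains this half, in which case $R_j\le x$. In both cases $R_j\le(o_j+x)/\varepsilon$, so
$$\sum_{j\in\mathcal C}R_j^p\le\tau':=3\cdot2^{p-1}\varepsilon^{-p}\tau.$$

Use the notation $m_j,V_j,b_j$ of Section 2, with $S=S_0$. Minimize $\sum_{j\in J'}(V_j+(1-m_j)b_j)$ over $0\le u_{ji}\le z_i\le1$, subject to:

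1. $|S_0|+z(F)\le k$.
2. $m_j\le1$, with equality if $d(j,S_0)>R_j$.
3. $u_{ji}=0$ if $d(j,i)>R_j$.
4. $\sum_jR_j^pu_{ji}\le\tau'z_i$ for each $i$.
5. $z(B(j,r(j)))\ge1$ for every $j\in J$ with $d(j,S_0)>r(j)$.

The solution $O$ gives a feasible point, so the LP value is at most $\sum_{j\in J'}o_j^p$. Let $\Phi=\sum_{j\in J'}\phi_j$. Its initial value $\Phi_0$ is at most $\alpha(0)+\beta(0)$ times the LP value.

### 4.2 Moves

Suppose $z(F)\ge1$. For $h$ in the support, put
$$K_h=\sum_i z_iq_{hi},\qquad\lambda_h=1/\max(1,K_h/L).$$
*Move $h$* does three things:

- It adds $h$ to $S$.
- It multiplies each $z_i$ by $1-\lambda_hq_{hi}$.
- It replaces each client's $u$ by $(1-\lambda_h)u+\lambda_hu'$, where $u'$ is the client's better option from Section 2.

Since $u'\le u$, the potential with $b=b_h$ is convex along the segment from $u$ to $u'$. Its value at $u$ is at most $\phi$. Hence $\Phi$ increases by at most $\lambda_h\mathcal D_h$, where $\mathcal D_h=\sum_jD_{jh}$.

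The ratios $u_{ji}/z_i$ never increase, so $u\le z$ and constraint 4 persist. Applying (2) to the first move that changes the relevant mass gives two invariants:

- If $m_j<1$, then $d(j,S)\le\gamma R_j$.
- Every $j\in J$ has $d(j,S)\le\gamma r(j)$ or $z(B(j,r(j)))\ge1$.

In the next two estimates, $t\le H$ and the implicit constants are independent of $L$ and $\tau$.

By the first invariant and (2), we have $\phi_j=O(R_j^p)$, and $b_{jh}=O(R_j^p)$ whenever $\Delta_{jh}>0$. Thus $|D_{jh}|=O(R_j^p)(u_{jh}/z_h+\Delta_{jh})$. Constraint 4 now gives
$$\lambda_h|\mathcal D_h|=O(\tau'L).\tag{10}$$

For each client, the negative parts satisfy $\sum_h z_h(D_h)_-\le\phi+(\alpha+2\beta)V$. Together with (4), this gives
$$\sum_h z_h|\mathcal D_h|=O(\Phi).\tag{11}$$

### 4.3 Controlling budget and cost together

Let $M=|S_0|+(\text{number of moves made})+z(F)$. Move $h$ changes $M$ by $x_h=1-\lambda_hK_h\in[1-L,1]$. Give it the rate
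$$w_h=\frac{z_h}{\lambda_h}\cdot\begin{cases}1&K_h\le1,\\1+4/L&K_h>1.\end{cases}$$
By (1), $\sum_h z_h(1-K_h)=0$. In particular, $\sum_h w_h\le4|F|$ for $L\ge7$.

**Budget.** We use $e^x-1\le x+|x|/L$, valid for $|x|\le1/L$. If $K_h\le1$, this gives
$$w_h(e^{x_h/L^2}-1)\le L^{-2}(1+1/L)\,z_h(1-K_h).$$
The same bound holds if $K_h>1$. In that case $x_h/\lambda_h\le-(1-1/L)(K_h-1)$, and $(1+4/L)(1-1/L)^2\ge1+1/L$ for $L\ge7$. Summing over $h$,
$$\sum_h w_h(e^{x_h/L^2}-1)\le0.\tag{12}$$

**A joint potential.** Put $\xi=\varepsilon/(3L^2)$ and $\Lambda=\varepsilon^{-1}\ln(2/\xi)$. Define
$$\Gamma=e^{(M-k)/L^2}+\xi\,e^{\Lambda(\Phi-\Phi_0-\varepsilon t/H)}.$$
Initially $\Gamma\le1+\xi$. We will maintain $\Gamma\le1+2\xi$, which implies
$$M\le k+\varepsilon,\qquad\Phi\le\Phi_0+2\varepsilon.\tag{13}$$

By (11), we can choose $L$ so that $(6/L)\sum_h z_h|\mathcal D_h|\le\varepsilon/H$ whenever (13) holds. By (10), we can then choose $\tau$ so that $\Lambda\lambda_h|\mathcal D_h|\le1/L$. Validity of the schedule gives
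$$\sum_h w_h(e^{\Lambda\lambda_h\mathcal D_h}-1)\le\Lambda\sum_h z_h\Big(\mathcal D_h+\frac6L|\mathcal D_h|\Big)\le\Lambda\Big(-\partial_t\Phi+\frac\varepsilon H\Big).\tag{14}$$

**The step.** For small $\delta>0$, consider making move $h$ with probability $\delta w_h$, making no move with the remaining probability, and then advancing $t$ by $\delta$. By (12) and (14), the first-order change in $\mathbb E\Gamma$ is nonpositive.

The remaining error is $O(\delta^2|F|)$, with a constant independent of the instance. Indeed, $\sum_jV_j\le1$ bounds the first two time derivatives of $\Phi$. Also, $\partial_t\Phi$ is changed by a move only with probability at most $4\delta|F|$.

The algorithm deterministically takes the outcome with the smallest $\Gamma$. Choose $1/\delta$ to be a sufficiently large constant integer multiple of $|F|$. The total error over $H/\delta$ steps is then at most $\xi/2$, so (13) always holds. We stop when $z(F)<1$ or $t=H$.

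*Precision.* Real quantities are evaluated to polynomially many bits. The fractions $\lambda_h$ and $\lambda_hq_{hi}$ are rounded down to a fixed polynomial precision, preserving their order. Zeros are preserved, so the invariants hold exactly. The exponentially small errors in $\Gamma$ fit within the unused margin $\xi/2$.

**If we stop with $z(F)<1$,** then $S$ is $\gamma$-fair by the second invariant, and $|S|\le k$.

- If $|S|=k$, then $m_j\le z(F)\le\varepsilon$, so the cost on $J'$ is at most $\Phi/(1-\varepsilon)$.
- If $|S|<k$, add the best single facility. Adding facility $i$ with probability $z_i$ would cost at most $\sum_j(V_j+(1-m_j)b_j)\le\Phi$ in expectation, and the best choice does at least as well.

### 4.4 Finishing at time H

At time $H$,
$$\sum_j\big(18^pV_j+(1-m_j)b_j\big)\le\Phi.$$
We finish with a version of the rounding in [KLS] that loses $18^p$ on $V_j$ and nothing on $b_j$.

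Consider the clients with $d(j,S)>\gamma r(j)$ in increasing order of $r(j)$. Greedily select a maximal family $\mathcal B$ of disjoint sets $F\cap B(j,r(j))$. Each has mass at least $1$. Opening a facility in each selected set serves all these clients within $3r(j)$.

Split facilities into co-located copies, so that each $u_j$ is the restriction of $z$ to a set $F_j$. Initialize $\pi_j=b_j$ and an empty family $\mathcal K$. Put $\Omega=2\Phi_0+1$. Over $z_i,\zeta\in[0,1]$, minimize
$$\Omega\zeta+\sum_{j\in J'}\Big(18^p\sum_{i\in F_j}z_id(j,i)^p+(1-z(F_j))\pi_j\Big)$$
subject to
$$z(F)\le k-|S|+\zeta,\quad z(B)\ge1\ (B\in\mathcal B),\quad z(K)=1\ (K\in\mathcal K),\quad z(F_j)\le1\ (j\in J').$$
The current $z$ with $\zeta=\varepsilon$ is feasible. Its value is at most $\Phi_0+2\varepsilon+\Omega\varepsilon<\Omega$.

Whenever $z(F_j)=1$ for some $j$, let $R=\max_{i\in F_j}d(j,i)$ and update as follows.

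1. If $F_j$ meets a member of $\mathcal K$ of radius at most $2R$, leave $\mathcal K$ unchanged. Otherwise, delete all members that $F_j$ meets, and insert the current set $F_j$ with center $j$ and radius $R$.
2. Set $\pi_j=(9R)^p$, and remove from $F_j$ all elements at distance at least $R/2$ from $j$.

An update preserves feasibility and strictly shrinks $F_j$. It does not increase the objective, since each removed element has $18^pd(j,i)^p\ge(9R)^p$.

When no update applies, move to an optimal vertex of the LP. Stop if no update applies there either. This takes polynomial time.

At the final vertex, no constraint $z(F_j)\le1$ is tight. After substituting $1-\zeta$ for $\zeta$, the other constraints form two laminar families with integer bounds: $\mathcal K$, and $\mathcal B$ together with the budget constraint. Such a system is totally unimodular, so the vertex is integral.

It follows that every $z(F_j)$ is zero. Also $\zeta=0$, because the objective is below $\Omega$. The selected set $T$ therefore hits every member of $\mathcal B$, and
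$$|S\cup T|\le k,\qquad\sum_j\pi_j\le\Phi_0+O(\varepsilon).$$

Every set ever inserted with center $j$ and radius $R$ has $d(j,T)\le3R$. This is clear if it survives. Otherwise it was deleted by an intersecting set of radius $R'<R/2$, and backward induction gives $d(j,T)\le R+R'+3R'\le3R$.

If an update did not insert $F_j$, then $d(j,T)\le R+2R+6R=9R$. Hence $d(j,S\cup T)^p\le\pi_j$ for every $j\in J'$.

In every case the output is $\gamma$-fair, has at most $k$ facilities, and costs at most $\Phi_0+O(\varepsilon)$ on $J'$. Clients outside $J'$ pay at most $1+O(\varepsilon)$ times their optimal cost. This proves Theorem 5. ∎

## 5. Fairness below 3: proof of Theorem 3

Let $G$ contain a $K$-clique. We may assume $K\ge13$, since smaller cliques can be found by enumeration. Repeatedly delete vertices of degree below $K-1$. The remaining graph has $\nu$ vertices and an edge set $E$ with $|E|\ge\nu(K-1)/2$. Set
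$$D=\lfloor(K-1)/12\rfloor,\qquad g=KD,\qquad W=2|E|,\qquad k=|E|-g+1.$$
Then $g\le\nu D\le|E|/6$ and $g=\Omega(K^2)$.

**Construction.** Create the following locations.

- For each edge $e$, a location holding $W-6g\ge W/2$ points.
- For each vertex $x$ and each $i\in[D]$, a *hub* $(x,i)$ holding $6g$ points.
- For each edge $e$, endpoint $x\in e$ and $i\in[D]$, a *link* $(e,x,i)$ holding one point. It is adjacent to $e$ and to $(x,i)$.

Use the shortest-path metric, truncated at $3$. The number of points so far is at most
$$|E|W-5g|E|+2D|E|\le(k-1)W.$$
Add one more location, at distance $3$ from all others, holding enough points to make $n=kW$.

The extra location holds at least $W=n/k$ points, so its fair radius is $0$. A link has fair radius $1$. Edge locations and hubs have fair radius at least $2$, since their unit balls contain fewer than $W$ points.

**A cheap 1-fair solution.** Open the extra location, the $g$ hubs of the clique, and all edge locations except those of $2g$ clique edges. This uses exactly $k$ centers.

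Every link has a center within distance $1$, so every edge location and hub has one within distance $2$. The solution is therefore 1-fair, and
$$\mathrm{OPT}\le2^p\big(2gW+6g\nu D+2D|E|\big)\le4\cdot2^pgW.$$

**Recovering a dense subgraph.** Let $S$ be the set of locations opened by an $(a,\gamma)$-approximation with $\gamma<3$. It contains the extra location.

Let $Y$ be the set of edge locations outside $S$. Each contributes at least $W/2$ to the cost, so $|Y|\le a'g$, where $a'=8\cdot2^pa$. Let $Z$ be the set of hubs and links in $S$. The budget gives $|Z|\le|Y|-g$.

Let $X\subseteq Y$ consist of the edges that have no link in $S$. Then $|X|\ge|Y|-|Z|\ge g$.

Take $e\in X$, $x\in e$ and $i\in[D]$. Since $\gamma<3$, the link $(e,x,i)$ has a center within distance $2$. That center is neither $e$ nor a link of $e$. It must therefore be the hub $(x,i)$ or a link adjacent to that hub.

Each element of $Z$ accounts for only one hub in this way. Hence the edges of $X$ have at most $|Z|/D\le a'K$ endpoints in total.

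We have found at most $a'K$ vertices spanning $\Omega(K^2)$ edges. If there are more than $K$, repeatedly delete a vertex of minimum degree; this never decreases the fraction of pairs that are edges. If there are fewer, add arbitrary vertices. The result is a set of $K$ vertices spanning $\Omega(K^2/a'^2)$ edges. ∎
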